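\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\Nb}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\Con}{\mathscr C}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\renewcommand{\d}{\partial}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Branching geodesics and wave controllability]
{Branching geodesics and the limits of geometric control on a rough compact manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

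\begin{document}
\begin{abstract}
The geodesics of a $\Con^1$-metric may branch. The wave equation is known to be exactly controllable if all of them reach the control region. Conversely, controllability is known to force at least one geodesic with any given initial data to do so. We prove that neither condition characterizes controllability, and that no condition on geodesics can. On the four-dimensional torus we construct metrics $g^c$, $c>0$, of class $\Con^{1,\alpha}$ for all $\alpha<1$, that all have the same geodesics, and such that waves are controllable from a fixed region exactly when $c$ lies in a prescribed open set. We also find the exact threshold of the phenomenon: on the class of metrics whose first derivatives have modulus of continuity $\vr$, geodesics determine controllability if and only if $\int_0^1 (r\vr(r))^{-1/2}dr=\infty$. Below this threshold, geometric control remains necessary for controllability to be stable under perturbations, and it is necessary for a generic $\Con^1$-metric.
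\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a smooth metric, the exact controllability of waves is a property of geodesics. Rauch and Taylor \cite{RT} and Bardos, Lebeau and Rauch \cite{BLR} proved that it holds under the geometric control condition (GCC): every geodesic reaches the control region in the given time. The converse follows from the existence of waves concentrated on any given geodesic \cite{Ralston,BG}. Burq \cite{Burq} brought the theory down to $\Con^2$-metrics.

More recently, Burq, Dehman and Le Rousseau reached $\Con^1$-metrics, on compact manifolds without boundary in \cite{BDLR0} and with boundary in \cite{BDLR1,BDLR2}. At this regularity geodesics exist but may branch \cite{HW}, and the geometric condition splits in two. It is sufficient that \emph{all} geodesics reach the control region \cite{BDLR0}. It is necessary that, for each initial position and velocity, \emph{at least one} of them does \cite{BDLR1}. The sharpness of each of these conditions is stated as an open question in \cite[Section 1.4]{BDLR1}.

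One may expect the true condition to lie in between, with the energy carried by a distinguished family of branches. Natural candidates are the limits of nonbranching geodesics, or the limits of geodesics of regularized metrics. The selection of branches has been studied for the semiclassical Schr\"odinger equation. The splitting of particular wave packets at the top of the potential $-|y|^{1+\alpha}$ is analyzed in \cite{AP,ED}. Gannot and Wunsch \cite{GaW} ask what happens along the rays that stick to a singular hypersurface of such a potential. Galkowski and Wunsch \cite{GW} prove propagation for conormal potentials in situations where rays remain unique.

In the present article we show that no such family exists. \emph{Two metrics can have exactly the same geodesics, while waves are controllable for one and not for the other.} We answer both questions of \cite{BDLR1} in the negative, on every compact manifold of dimension at least two. We also determine the regularity at which geodesics cease to govern controllability. In the logarithmic scale, it is the modulus of continuity $r\log^2(1/r)$ for the first derivatives of the metric.

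The examples are built from surfaces of revolution with a closed geodesic so unstable that nearby geodesics leave it in bounded time. On a sequence of thin strips we modulate the repulsive force. The modulation is too weak to change the sign of the force, so geodesics still escape. Yet the $n$th strip acts as a mirror for waves of one frequency $\lambda_n$, and lets all other frequencies pass. We then take a product of two such surfaces and multiply the metric of one factor by a constant. This does not change the geodesics, but it detunes the two sequences of mirrors.

The mirrors are of von Neumann--Wigner type \cite{vNW}. We design them with Pr\"ufer variables, a standard device for producing embedded eigenvalues; see \cite{Naboko,KLS}, and \cite{CK,Liu} for Stark type operators. Placing resonant oscillations on shrinking intervals is also the idea behind the counterexample of Castro and Zuazua \cite{CZ} for H\"older coefficients, a regularity at which there are no geodesics. What is new here is that the oscillations must leave the geodesic picture unchanged, and that a uniform estimate is needed at all the frequencies that are \emph{not} resonant.

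\subsection{Outline}
The setting and the results are given in the rest of this introduction. Section~\ref{sec:tools} reduces observability to a statement on quasimodes and recalls Pr\"ufer variables. The surfaces are constructed in Section~\ref{sec:surface}, and the estimate at nonresonant frequencies is proven in Section~\ref{sec:nonres}. Section~\ref{sec:proofs} contains the proofs of Theorems~\ref{th:main} and~\ref{th:sharp}. The positive results, Theorems~\ref{th:threshold} and~\ref{th:stable}, are proven in Section~\ref{sec:nec}.

\subsection{Setting}
Below, $\M$ is a smooth compact connected manifold without boundary, of dimension $d\geq2$, and $g$ is a $\Con^1$-metric on $\M$. We write $\T=\R/2\pi\Z$. As in \cite{BDLR0} we consider the operator and the energy
\[
P_g=\d_t^2-\Delta_g+1,\qquad
\E(u)=\tfrac12\big(\|\d_tu\|_{L^2}^2+\|\nabla_{\!g}u\|_{L^2}^2+\|u\|_{L^2}^2\big).
\]
A geodesic is any solution of the geodesic equation. Its coefficients are continuous, so solutions exist for all initial data and extend to $\R$.

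A \emph{modulus} is a continuous, concave, nondecreasing function $\vr$ on $[0,\infty)$ that vanishes at $0$ only. Then $\vr(r)/r$ is nonincreasing. A metric is of class $\Con^{1,\vr}$ if, in local charts, its first derivatives have modulus of continuity $C\vr$ for some $C>0$. We set
\[
I(\vr)=\int_0^1\frac{dr}{\sqrt{r\vr(r)}}.
\]
This integral is finite for $\vr(r)=r^\alpha$, $0<\alpha<1$. If $\vr(r)=r\log^\beta(1/r)$ near $0$, it is finite if and only if $\beta>2$.

\subsection{Exact controllability and observability}
Let $\omega\subset\M$ be open and nonempty, and let $T>0$.

\begin{definition}
The metric $g$ is \emph{observable from $\omega$ in time $T$} if there exists $C>0$ such that all finite energy solutions of $P_gu=0$ satisfy
\begin{equation}\label{eq:obs}
\E(u)\leq C\int_0^T\|\d_tu(t)\|^2_{L^2(\omega)}\,dt .
\end{equation}
It is \emph{observable from $\omega$} if this holds for some $T$.
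\end{definition}

Inequality \eqref{eq:obs} is equivalent to exact controllability in $H^1\oplus L^2$ in time $T$, with controls in $L^2((0,T)\times\omega)$; see \cite[Proposition 1.6]{BDLR0}. We state all results in terms of observability.

\begin{definition}
Geodesics being traveled at speed one, $(\omega,T)$ fulfills
\begin{itemize}
\item the \emph{GCC} if every geodesic meets $\omega$ at some time in $(0,T)$;
\item the \emph{closed GCC} if every geodesic meets $\overline\omega$ at some time in $[0,T]$;
\item the \emph{weak GCC} if, for all initial data, at least one geodesic with these data meets $\omega$ at some time in $(0,T)$.
\end{itemize}
\end{definition}

For a smooth metric, the GCC is sufficient for \eqref{eq:obs} and the closed GCC is necessary. The difference between the two only concerns the boundary of $(0,T)\times\omega$, and it plays no role in our examples. The first implication persists in low regularity.

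\begin{theorem}[{\cite[Theorems 1.11 and 1.12]{BDLR0}}]\label{th:BDLR}
If $(\omega,T)$ fulfills the GCC for a $\Con^1$-metric $g$, then $g$ is observable from $\omega$ in time $T$. So is every metric close enough to $g$ in the Lipschitz topology.
\end{theorem}

\subsection{Main results}

\subsubsection{Lack of a geodesic criterion}
Our main result is the following theorem.

\begin{theorem}[Same geodesics, different controllability]\label{th:main}
Assume $I(\vr)<\infty$, and let $K$ be a nonempty closed subset of $(0,\infty)$. There exist two $\Con^{1,\vr}$-metrics $g_1,g_2$ on $\T^2$, a closed curve $\Gamma\subset\T^4$ and a compact neighborhood $\Nb$ of $\Gamma$ with the following properties.
\begin{enumerate}
\item The metrics $g^c=g_1\oplus c\,g_2$, $c>0$, all have the same geodesics, and $\Gamma$ is one of them.
\item Let $\omega$ be open, with $\T^4\setminus\Nb\subset\omega$ and $\overline\omega\cap\Gamma=\emptyset$. Then $g^c$ is observable from $\omega$ if and only if $c\notin K$.
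\end{enumerate}
\end{theorem}

\begin{remark}
The metrics $g^c$ have the same Christoffel symbols. Hence no condition that involves only $\omega$ and the set of geodesics can be equivalent to observability. If $g_1$ and $g_2$ are regularized, the resulting products again have geodesics that do not depend on $c$. A selection of branches by such a regularization does not help either.
\end{remark}

The two known conditions already fail to be sharp on surfaces.

\begin{theorem}[Lack of sharpness]\label{th:sharp}
Assume $I(\vr)<\infty$. On any $\M$ there exist a closed curve $\Gamma$, a compact neighborhood $\Nb$ of $\Gamma$, and $\Con^{1,\vr}$-metrics $g^\sharp$ and $g^\flat$ for which $\Gamma$ is a geodesic, such that the following holds for every open set $\omega$ with $\M\setminus\Nb\subset\omega$ and $\overline\omega\cap\Gamma=\emptyset$.
\begin{enumerate}
\item For $g^\sharp$, the weak GCC holds for some $T$, yet $g^\sharp$ is not observable from $\omega$ in any time.
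\item For $g^\flat$, the closed GCC fails for all $T$, yet $g^\flat$ is observable from $\omega$.
\end{enumerate}
\end{theorem}

\begin{remark}
On $\T^2$ the two metrics have the same phase portrait. For both, every geodesic that does not run along $\Gamma$ for a time interval reaches $\omega$ in a uniform time; see Lemma~\ref{lem:geod}. For $g^\sharp$, waves thus follow a geodesic that is not a limit of nonbranching geodesics. With $\vr(r)=r\log^3(1/r)$ near $0$, all our metrics belong to $\Con^{1,\alpha}$ for every $\alpha<1$.
\end{remark}

\subsubsection{The regularity threshold}
The assumption $I(\vr)<\infty$ cannot be relaxed.

\begin{theorem}[Threshold]\label{th:threshold}
For a modulus $\vr$, the following statements are equivalent. Statements \textup{(2)--(4)} refer to all manifolds $\M$, all $\Con^{1,\vr}$-metrics, and all $(\omega,T)$.
\begin{enumerate}
\item $I(\vr)=\infty$.
\item Observability from $\omega$ in time $T$ implies the closed GCC.
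\item The weak GCC implies observability from $\omega$ in time $T$.
\item If $g$ and $\tilde g$ have the same geodesics and $g$ is observable from $\omega$, then $\tilde g$ is observable from every open neighborhood of $\overline\omega$.
\end{enumerate}
\end{theorem}

\subsubsection{What geometric control characterizes}
Theorem~\ref{th:BDLR} gives more than observability, since its conclusion is stable under perturbations. In this form it has a converse.

\begin{theorem}[Stable and generic necessity]\label{th:stable}
\leavevmode
\begin{enumerate}
\item Let $g$ be a $\Con^1$-metric. If all smooth metrics in a $\Con^1$-neighborhood of $g$ are observable from $\omega$ in time $T$, then $(\omega,T)$ fulfills the closed GCC for $g$.
\item There is a dense $G_\delta$ set of $\Con^1$-metrics on $\M$ for which, for all $(\omega,T)$, observability implies the closed GCC.
\end{enumerate}
\end{theorem}

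\subsubsection{Some open questions}
Theorem~\ref{th:main} uses a product of two surfaces, and we do not prove an analogue in dimensions two and three. Generalized geodesics can also branch on a smooth manifold with boundary, at points of contact of infinite order; see \cite[Section 1.4]{BDLR1}. The present article does not decide whether the GCC is necessary in that case.

\section{Quasimodes and Pr\"ufer variables}\label{sec:tools}

\subsection{Invisible sequences}
We call $(\lambda_k,u_k)$ an \emph{invisible sequence} for $(g,\omega)$ if $\lambda_k\to+\infty$, $u_k\in H^2(\M)$, and
\[
\|u_k\|_{L^2}=1,\qquad \|(\Delta_g+\lambda_k^2)u_k\|_{L^2}=o(\lambda_k),\qquad \|u_k\|_{L^2(\omega)}\to0 .
\]
The functions $w_k=\lambda_k^{-1}e^{i\lambda_kt}u_k$ then satisfy $\E(w_k)\to1$, and $P_gw_k\to0$ in $L^2_{\rm loc}(\R\times\M)$.

\begin{proposition}\label{prop:crit}
A $\Con^1$-metric $g$ is observable from $\omega$ if and only if there is no invisible sequence for $(g,\omega)$.
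\end{proposition}

\begin{proof}
Given an invisible sequence, the exact solutions with the same initial data as $w_k$ differ from $w_k$ by $o(1)$ in energy on bounded time intervals. They contradict \eqref{eq:obs} for every $T$.

For the converse we use the spectral criterion of \cite{RTTT}. It states that $g$ is observable from $\omega$ if there exist $\eps,c>0$ such that $\|u\|_{L^2(\omega)}\geq c\|u\|_{L^2}$ whenever $u$ is a combination of eigenfunctions of $(1-\Delta_g)^{1/2}$ with eigenvalues in an interval of length $\eps$. If this fails, there are normalized $u_k$ with spectrum in $[\lambda_k,\lambda_k+1/k]$ and $\|u_k\|_{L^2(\omega)}\to0$. If $\lambda_k$ had a bounded subsequence, we would obtain a nonzero eigenfunction vanishing in $\omega$. Unique continuation for Lipschitz metrics \cite{AKS} excludes this. Thus $\lambda_k\to\infty$ and the sequence is invisible.
\end{proof}

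We use the following form of \cite[Proposition 3.7 and Theorem 1.10]{BDLR0}. Let $w_k\rightharpoonup0$ in $H^1_{\rm loc}(\R\times\M)$ with $P_gw_k\to0$ in $L^2_{\rm loc}$, and let $\mu$ be an associated $H^1$-microlocal defect measure. With $p=-\tau^2+|\xi|_g^2$, one has
\begin{equation}\label{eq:mdm}
\begin{gathered}
\supp\mu\subset\{p=0\},\qquad {}^t\mathrm H_p\,\mu=0,\\
\text{and $\supp\mu$ is a union of maximal bicharacteristics.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:momentum}
Let $X$ be a smooth real vector field such that $g(X,\dot\gamma)\equiv0$ for every geodesic $\gamma:\R\to\M\setminus\omega$. Then every invisible sequence satisfies $\|Xu_k\|_{L^2}=o(\lambda_k)$.
\end{lemma}

\begin{proof}
Let $\mu$ be a defect measure of a subsequence of $w_k=\lambda_k^{-1}e^{i\lambda_kt}u_k$. Since $\d_tw_k\to0$ in $L^2_{\rm loc}(\R\times\omega)$ and $\tau\neq0$ on $\supp\mu$, the measure vanishes above $\R\times\omega$. By \eqref{eq:mdm}, its support consists of bicharacteristics above geodesics that never meet $\omega$. The symbol $\langle\xi,X\rangle$ therefore vanishes on $\supp\mu$, and $Xw_k\to0$ in $L^2_{\rm loc}$.
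\end{proof}

\subsection{Pr\"ufer variables}
Let $h>0$, and let $q$ be a positive $\Con^1$-function on an interval. If $v\neq0$ is a real solution of $h^2v''+qv=0$, write $v=Rq^{-1/4}\sin\theta$ and $hv'=Rq^{1/4}\cos\theta$ with $R>0$. Then
\begin{equation}\label{eq:prufer}
\theta'=\frac{\sqrt q}{h}+\frac{q'}{4q}\sin2\theta,\qquad
(\log R)'=-\frac{q'}{4q}\cos2\theta .
\end{equation}
All oscillatory integrals below are estimated by the next lemma.

\begin{lemma}\label{lem:osc}
Let $y_0\in\R$, $\ell>0$, $A\geq1$, and set $s=y-y_0$. Let $G$ be Lipschitz on a compact interval $J\subset\{s\geq\ell\}$. Let $\psi,\Omega$ be real $\Con^1$-functions near $\supp G$ such that, almost everywhere on $\supp G$,
\[
s|G|+s^2|G'|+s|\psi'-\Omega|\leq A,\qquad s|\Omega'|\leq A|\Omega|,\qquad A|\Omega|\geq s^{1/2}\ell^{-3/2}.
\]
Then $|\int_JGe^{i\psi}dy|\leq C$, where $C$ depends on $A$ only.
\end{lemma}

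\begin{proof}
Write $Ge^{i\psi}=(G/\Omega)\big((-ie^{i\psi})'-(\psi'-\Omega)e^{i\psi}\big)$ and integrate by parts. The boundary terms are bounded since $|G/\Omega|\leq A^2(\ell/s)^{3/2}$. The remaining integrands are bounded by $3A^3\ell^{3/2}s^{-5/2}$.
\end{proof}

\section{Surfaces of revolution with resonant frequencies}\label{sec:surface}

In Sections~\ref{sec:surface} to~\ref{sec:proofs} we assume $I(\vr)<\infty$. In particular $\vr(r)/r\to\infty$ as $r\to0$.

\subsection{A model mirror}
For $n\geq2$ set $L_n=2^{25n}$. Choose $\chi_n\in\Con_c^\infty((2^n,2L_n))$ with $0\leq\chi_n\leq1$, $\chi_n=1$ on $[2^{n+1},L_n]$, and $|Y\chi_n'(Y)|\leq C$. In this subsection constants do not depend on $n$.

We define an even potential $V_n$ together with the solution $W_n$ of
\[
W_n''+V_nW_n=0,\qquad W_n(0)=1,\quad W_n'(0)=0 .
\]
On $[0,1]$ set $V_n(Y)=Y^2/2$. This determines a Pr\"ufer angle $\theta_n(1)$ for $W_n$, with $h=1$. For $Y\geq1$ let $(V_n,\theta_n)$ solve
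\begin{equation}\label{eq:feedback}
V_n'=Y\big(1+\tfrac12\chi_n\cos2\theta_n\big),\qquad
\theta_n'=\sqrt{V_n}+\frac{V_n'}{4V_n}\sin2\theta_n .
\end{equation}
The solution is global, because $Y^2/4\leq V_n\leq3Y^2/4$. By \eqref{eq:prufer}, $\theta_n$ is the Pr\"ufer angle of $W_n$ on $[1,\infty)$. We denote the amplitude by $R_n$.

\begin{lemma}\label{lem:model}
For $Y\geq1$ one has $|\theta_n'-\sqrt{V_n}|\leq C/Y$ and $|\theta_n''|\leq C$. For $Y\geq L_n$ one has $R_n(Y)\leq C4^{-n}$.
\end{lemma}

\begin{proof}
The first bound is read from \eqref{eq:feedback}. It gives $|V_n''|\leq CY^2$, and the second bound follows by differentiating the equation for $\theta_n$. Next, by \eqref{eq:prufer},
\[
(\log R_n)'=-\frac{Y}{4V_n}\Big(\cos2\theta_n+\frac{\chi_n}4\cos4\theta_n+\frac{\chi_n}4\Big).
\]
The first two terms have bounded primitives, by Lemma~\ref{lem:osc} with $y_0=0$, $\ell=1$, and $\Omega=2\sqrt{V_n}$ or $4\sqrt{V_n}$. Since $Y/(4V_n)\geq1/(3Y)$, for $Y\geq L_n$ we obtain
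\[
\log R_n(Y)\leq C-\frac1{12}\log\frac{L_n}{2^{n+1}}\leq C'-2n\log2. \qedhere
\]
\end{proof}

\subsection{The metrics}
Let $n_0\geq2$ be an absolute integer, fixed after \eqref{eq:phase} below. Given positive integers $\lambda_n$, $n\geq n_0$, set
\[
h_n=1/\lambda_n,\quad y_n=(2^{-n}h_n)^{1/2},\quad a_n=2^{-n}y_n,\quad b_n=2L_ny_n,\quad Z_n=[a_n,b_n].
\]
We call $(\lambda_n)$ \emph{admissible} if $b_{n_0}\leq1$, $b_{n_0}\vr(b_{n_0})\leq1/2$, and
\begin{equation}\label{eq:adm}
\vr(b_n)\geq4^nL_n^2\,b_n,\qquad 4^{n+1}b_{n+1}\leq a_n,\qquad n\geq n_0 .
\end{equation}
These conditions hold as soon as each $\lambda_n$ is large enough in terms of the previous ones. We fix such a sequence and define, for $0<y\leq2$,
\[
F_0(y)=\min\Big(\vr(y),\ \min_{n\geq n_0}4^n\max\big(a_n,\,y,\,y^2/b_n\big)\Big).
\]
The function $F_0$ is positive and nondecreasing, and $F_0(y)/y^2$ is nonincreasing. Thus it is locally Lipschitz, with $0\leq F_0'\leq2F_0/y$. By \eqref{eq:adm}, $F_0(y)=4^ny$ on $Z_n$. Moreover,
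\begin{equation}\label{eq:time}
T_*:=\int_0^2\frac{ds}{\sqrt{sF_0(s)}}\leq\int_0^2\frac{ds}{\sqrt{s\vr(s)}}+\sum_{n}2^{-n}\Big(4+\log\frac{b_n}{a_n}\Big)<\infty ,
\end{equation}
since $b_n/a_n=2^{26n+1}$.

On $Z_n$ set $\chi(y)=\chi_n(y/y_n)$ and, where $y\geq y_n$, set $\varphi(y)=\theta_n(y/y_n)$. Set $\chi=0$ outside the intervals $Z_n$. Define
\[
F=F_0\big(1+\tfrac12\chi\cos2\varphi\big),\qquad U(y)=\int_0^{|y|}F(r)\,dr,\quad |y|\leq2 .
\]
Then $F_0/2\leq F\leq3F_0/2$, and $U<1$ on all the $Z_n$. Since $F_0(y/2)\geq F_0(y)/4$,
\begin{equation}\label{eq:U}
\tfrac1{16}(y-y_0)F_0(y)\leq U(y)-U(y_0)\leq\tfrac32(y-y_0)F_0(y),\qquad0\leq y_0\leq y\leq2 .
\end{equation}

On $Z_n$ one has $F(y)=4^ny_nV_n'(y/y_n)$, so that $U(y)-4^ny_n^2V_n(y/y_n)$ is constant there. On $[0,a_n]$ both terms of this difference lie in $[0,3y_n^2/2]$. Hence
\begin{equation}\label{eq:compare}
\big|U(y)-4^ny_n^2V_n(y/y_n)\big|\leq2y_n^2,\qquad|y|\leq b_n .
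\end{equation}
Recall that $h_n=2^ny_n^2$. Lemma~\ref{lem:model} and \eqref{eq:compare} give, on $Z_n\cap\supp\chi$ and with absolute constants,
\begin{equation}\label{eq:phase}
\sigma:=\frac{h_n\varphi'}{\sqrt U}=1+O(4^{-n}),\qquad|\varphi''|\leq C\frac{\varphi'}{y} .
\end{equation}
We fix $n_0$ so large that $1/2\leq\sigma\leq2$.

We now check the regularity of $U$. On $Z_n\cap\supp\chi$ one has $F_0\varphi'\leq C4^nL_n^2\leq C\vr(y)/y$ by \eqref{eq:adm}. Therefore $0\leq F\leq C\vr(y)$ and $|F'|\leq C\vr(y)/y$. Let $0\leq y<y'\leq2$. The second bound if $y'\leq2y$, and the first one otherwise, give $|F(y')-F(y)|\leq C\vr(y'-y)$. So $U$ is of class $\Con^{1,\vr}$. We extend it to a nonnegative $\Con^{1,\vr}$-function on $\T$ and set
\[
g^\sharp=(1+U(y))(dx^2+dy^2)\quad\text{on }\T^2 .
\]
The metric $g^\flat$ is defined in the same way, with $\chi$ replaced by $0$. For both metrics the Laplacian is $(1+U)^{-1}(\d_x^2+\d_y^2)$, and \eqref{eq:U} holds.

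\subsection{Geodesics}
\begin{lemma}\label{lem:geod}
For $g^\sharp$ and $g^\flat$, the curve $\{y=0\}$ is a geodesic, and there exists $T_0>0$ with the following properties.
\begin{enumerate}
\item A unit speed geodesic that stays in $\{|y|\leq1\}$ for a time $T_0$ runs along $\{y=0\}$ during a subinterval.
\item A nonconstant geodesic that stays in $\{|y|\leq1\}$ for all $t\in\R$ lies in $\{y=0\}$.
\item The pair $(\{|y|>1\},T_0)$ fulfills the weak GCC.
\end{enumerate}
\end{lemma}

\begin{proof}
Along a unit speed geodesic, $\xi=(1+U)\dot x$ is constant. With $\eta=(1+U)\dot y$ and $E=1-\xi^2$, one has
\[
\eta^2=E+U(y),\qquad\dot\eta=\frac{U'(y)}{2(1+U(y))} .
\]
While $|y|\leq2$, the product $y\eta$ increases strictly, except when $y=\eta=0$. So $|y|$ first decreases, then possibly stays equal to $0$, and then increases. Let $y_0\geq0$ be the infimum of $|y|$ on one of the two monotone phases. Then $\eta^2\geq U(y)-U(y_0)$. By \eqref{eq:U} and \eqref{eq:time}, this phase lasts at most $4(1+U(2))T_*$. This proves (1) and (2).

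From a point where $y=\eta=0$, the relation $t=\int_0^y(1+U)U^{-1/2}$ defines a geodesic that leaves $\{y=0\}$ at once. Choosing this branch whenever such a point is reached proves (3).
\end{proof}

\subsection{Resonant and nonresonant frequencies}
The metric $g^\sharp$ traps waves at the frequencies $\lambda_n$.

\begin{proposition}\label{prop:res}
There exist nonzero $v_n\in\Con^2(\T)$, supported in $[-b_n,b_n]$, such that
\[
\|(\Delta_{g^\sharp}+\lambda_n^2)(e^{i\lambda_nx}v_n)\|_{L^2}\leq C2^{-n}\lambda_n\|v_n\|_{L^2} .
\]
\end{proposition}

\begin{proof}
Let $\zeta\in\Con_c^\infty((-2,2))$ equal $1$ on $[-1,1]$. With $Y=y/y_n$, set $v_n=\zeta(Y/L_n)W_n(Y)$. Since $h_n^2/y_n^2=4^ny_n^2$,
\[
h_n^2v_n''+Uv_n=\big(U-4^ny_n^2V_n\big)v_n+4^ny_n^2\big(2L_n^{-1}\zeta'W_n'+L_n^{-2}\zeta''W_n\big).
\]
For $L_n\leq|Y|\leq2L_n$, Lemma~\ref{lem:model} gives $|W_n'|+L_n|W_n|\leq C4^{-n}L_n^{1/2}$. The last term is thus $O(y_n^2)$ in $L^2(dY)$. The norm of $v_n$ in $L^2(dY)$ is bounded below, because $W_n$ does not depend on $n$ on $[-1,1]$. With \eqref{eq:compare} we find
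\[
\|h_n^2v_n''+Uv_n\|_{L^2}\leq Cy_n^2\|v_n\|_{L^2}=C2^{-n}h_n\|v_n\|_{L^2} .
\]
Multiplying by $\lambda_n^2/(1+U)$ gives the result.
\end{proof}

No other wave is trapped. This is the key estimate of the article.

\begin{proposition}\label{prop:nonres}
Let $0<\delta<1/10$. There exists $C_\delta>0$ such that the following holds for $\lambda\geq C_\delta$, $m\in\Z$ and $u=e^{imx}v(y)\in H^2(\T^2)$. If
\begin{equation}\label{eq:hyp}
\big|1-m^2/\lambda^2\big|\geq\delta\qquad\text{or}\qquad|\log(\lambda/\lambda_n)|\geq\delta\ \text{ for all }n,
\end{equation}
then
\[
\|u\|_{L^2}\leq C_\delta\big(\lambda^{-1}\|(\Delta_{g^\sharp}+\lambda^2)u\|_{L^2}+\|u\|_{L^2(|y|>1)}\big).
\]
For $g^\flat$ the same estimate holds without assumption \eqref{eq:hyp}.
\end{proposition}

\section{Nonresonant frequencies: proof of Proposition~\ref{prop:nonres}}\label{sec:nonres}

Set $h=1/\lambda$, $E=1-h^2m^2\leq1$ and $q=E+U$. It suffices to prove that
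\begin{equation}\label{eq:1d}
h^2v''+qv=hf\quad\Longrightarrow\quad\|v\|_{L^2(-1,1)}\leq C\big(\|f\|_{L^2(-2,2)}+\|v\|_{L^2(1<|y|<2)}\big).
\end{equation}
In this section constants may depend on $\delta$, but not on $h$ or $E$. We denote the sum of the two norms on the right by $N$.

If $E\leq-U(5/4)$, then $q\leq-c<0$ on $|y|\leq9/8$. Let $\zeta\in\Con_c^\infty((-9/8,9/8))$ be real and equal to $1$ on $[-1,1]$. Multiplying the equation by $\zeta^2\bar v$ gives $c\|\zeta v\|^2\leq h\|f\|\|\zeta v\|+h^2\|\zeta'v\|^2$, which implies \eqref{eq:1d}.

We now assume $E>-U(5/4)$. Set $y_0=0$ if $E\geq0$. If $E<0$, let $y_0\in(0,5/4)$ be the turning point, given by $q(y_0)=0$. Define $\ell>0$ by
\[
\ell^3F_0(y_0+\ell)=h^2 .
\]
For $h$ small one has $\ell\leq1/8$, uniformly in $E$. By \eqref{eq:U}, with $s=y-y_0$,
\begin{equation}\label{eq:q}
q(y)\geq\tfrac1{16}\,sF_0(y)\geq\tfrac1{16}\,h^2s\,\ell^{-3},\qquad y_0+\ell\leq y\leq2 .
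\end{equation}
We also note that
\begin{equation}\label{eq:ell}
\ell^2/h\leq\big(\ell/F_0(\ell)\big)^{1/2}\leq T_* .
\end{equation}
Set $y_1=\max(0,y_0-\ell)$ and $D=[y_1,2]$, and define
\[
\kappa=\big(q_++h^2/\ell^2\big)^{1/2},\qquad e(y)=\kappa|v|^2+\kappa^{-1}|hv'|^2 .
\]
The quantity $e$ measures the flux of the wave, and $\int_D\kappa^{-1}$ measures the time it takes to cross $D$. By \eqref{eq:time}, \eqref{eq:q} and \eqref{eq:ell},
\begin{equation}\label{eq:cross}
\int_D\kappa^{-1}dy\leq2\ell^2/h+4T_*\leq6T_* .
\end{equation}

\begin{lemma}\label{lem:flux}
If $h$ is small and $f=0$, then $e(y)\leq Ce(y')$ for all $y,y'\in D$.
\end{lemma}

A proof is given below. For general $f$, apply the Duhamel formula to the system satisfied by $(v,hv')$, whose source term is $(0,f)$. Lemma~\ref{lem:flux} and \eqref{eq:cross} give
\[
\sup_De\leq C\inf_De+C\Big(\int_D|f|\kappa^{-1/2}\Big)^2\leq C\inf_De+C\|f\|_{L^2(-2,2)}^2 .
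\]
On $[3/2,7/4]$ the function $\kappa$ is bounded above and below by positive constants. Multiplying the equation by $\zeta^2\bar v$, now with $\zeta\in\Con_c^\infty((1,2))$, gives $\|hv'\|_{L^2(3/2,7/4)}\leq CN$. Hence $\inf_De\leq CN^2$, and
\[
\sup_De\leq CN^2,\qquad\int_D|v|^2\leq\sup_De\int_D\kappa^{-1}\leq CN^2 .
\]
The same holds on $-D$, as $q$ is even. If $y_1=0$, this proves \eqref{eq:1d}.

If $y_1>0$, then $y_0>\ell$. On $[-y_1,y_1]$, \eqref{eq:U} gives
\[
-q\geq\tfrac1{16}\ell F_0(y_0)\geq\tfrac1{64}\ell F_0(y_0+\ell)=\tfrac1{64}h^2/\ell^2 .
\]
Multiply the equation by $\bar v$ and integrate over this interval. Since $|hv'||v|\leq e/2$,
\[
\frac{h^2}{64\ell^2}\|v\|^2_{L^2(-y_1,y_1)}\leq hN\|v\|_{L^2(-y_1,y_1)}+\frac h2\big(e(y_1)+e(-y_1)\big).
\]
With \eqref{eq:ell} we obtain $\|v\|_{L^2(-y_1,y_1)}\leq CN$. This concludes the proof of Proposition~\ref{prop:nonres}. \qed

\begin{proof}[Proof of Lemma~\ref{lem:flux}]
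We may assume that $v$ is real and nonzero.

\smallskip
\emph{Near the turning point.} On $[y_1,y_0+\ell]$ one has $|q-E_+|\leq\frac32h^2/\ell^2$ by \eqref{eq:U}. So $\kappa$ is comparable to the constant $\kappa_0=(E_++h^2/\ell^2)^{1/2}$. The function $e_0=\kappa_0v^2+\kappa_0^{-1}(hv')^2$ satisfies
\[
|e_0'|\leq\frac{|q-\kappa_0^2|}{h\kappa_0}\,e_0\leq\frac C\ell\,e_0 .
\]
The interval has length at most $2\ell$, so the Gr\"onwall lemma gives the result there.

\smallskip
\emph{Reduction to oscillatory integrals.} On $D'=[y_0+\ell,2]$, \eqref{eq:q} shows that $\kappa$ is comparable to $\sqrt q$. So $e$ is comparable to $R^2$, where $(R,\theta)$ are the Pr\"ufer variables of $v$. By \eqref{eq:prufer} it remains to bound, on all subintervals of $D'$, the integral of
\begin{equation}\label{eq:three}
\frac Fq\cos2\theta=\frac{F_0}q\cos2\theta+\frac{\chi F_0}{4q}\big(\cos(2\theta+2\varphi)+\cos(2\theta-2\varphi)\big).
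\end{equation}
For $j\in\{0,1,-1\}$ set $\psi=2\theta+2j\varphi$ and $\Omega=2\sqrt q/h+2j\varphi'$. Set $G=F_0/q$ if $j=0$, and $G=\chi F_0/q$ otherwise. We have $F_0/q\leq16/s$, $|F_0'|+F_0|\chi'|\leq CF_0/y$ and $y\geq s$. Together with \eqref{eq:phase}, this gives on $\supp G$
\[
s|G|+s^2|G'|+s|\psi'-\Omega|\leq C,\qquad s|\Omega'|\leq C\big(\sqrt q/h+|j|\varphi'\big).
\]
Moreover $\sqrt q/h\geq\frac14s^{1/2}\ell^{-3/2}$ by \eqref{eq:q}. Lemma~\ref{lem:osc} therefore applies to the first two terms of \eqref{eq:three}. For $g^\flat$ only the first term is present, and the proof is complete.

For $g^\sharp$, Lemma~\ref{lem:osc} also applies to the third term on any interval where
\begin{equation}\label{eq:nr}
|\log r|\geq\delta/10\ \text{ on }\supp\chi,\qquad r:=\frac{\sqrt q}{h\varphi'} .
\end{equation}
On the other hand, the integral of $|F\cos2\theta|/q\leq q'/q$ is bounded on any interval where $\max q\leq C\min q$. It thus suffices to show that \eqref{eq:nr} holds on $D'$ outside a bounded number of intervals of this second kind.

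\smallskip
\emph{Location of the resonances.} On $Z_n\cap\supp\chi$ one has
\[
r=\frac{h_n}{h\sigma}\Big(1+\frac EU\Big)^{1/2}.
\]
By \eqref{eq:phase} there exists $n_\delta$ such that $|\log\sigma|\leq\delta/4$ for $n\geq n_\delta$. We take $h$ so small that $h\leq h_n/10$ for $n<n_\delta$.

Consider first the part of $D'$ where $U\geq|E|/\delta$. If $|E|\geq\delta$, it meets no $Z_n$, because $U<1$ on $Z_n$. If $|E|<\delta$, the second alternative of \eqref{eq:hyp} holds. It gives $|\log(h\sigma/h_n)|\geq3\delta/4$ for all $n$, while $\frac12|\log(1+E/U)|\leq3\delta/5$. So \eqref{eq:nr} holds on this part of $D'$.

Consider now the interval $B\subset D'$ where $U<|E|/\delta$. If $E>0$, then $E\leq q\leq(1+1/\delta)E$ on $B$, and $B$ itself is an interval of the second kind. If $E<0$, then $|E|\leq U\leq|E|/\delta$ on $B$. By \eqref{eq:adm} and \eqref{eq:U}, $U(b_{n+1})\leq U(a_n)/2$. Hence $B$ meets a bounded number of the intervals $Z_n$. For each of them set
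\[
B_n=\Big\{y\in B\cap Z_n;\ \frac h{4h_n}\leq\Big(\frac qU\Big)^{1/2}\leq\frac{4h}{h_n}\Big\}.
\]
This is an interval, since $q/U$ is increasing. On $B_n$ one has $\max q\leq256\,\delta^{-1}\min q$. At the other points of $B\cap Z_n\cap\supp\chi$ one has $r\leq1/2$ or $r\geq2$, because $1/2\leq\sigma\leq2$. This concludes the proof.
\end{proof}

\section{Controllability and its failure: proof of Theorems~\ref{th:main} and~\ref{th:sharp}}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{th:main}}
Choose a sequence $(c_n)$ in $K$ that has every point of $K$ as a cluster point. By induction, choose integers $\lambda_{1,n}$ and $\lambda_{2,n}=\lceil c_n\lambda_{1,n}\rceil$ so large that both sequences are admissible and
\begin{equation}\label{eq:lac}
\min(\lambda_{1,n+1},\lambda_{2,n+1})\geq n\max(\lambda_{1,n},\lambda_{2,n}).
\end{equation}
Then $\lambda_{2,n}/\lambda_{1,n}-c_n\to0$. Let $g_i=(1+U_i(y_i))(dx_i^2+dy_i^2)$ be the metric $g^\sharp$ associated with $(\lambda_{i,n})_n$, and let $\Delta_i$ be its Laplacian. From here on, $(x_i,y_i)$ denote the coordinates on the $i$th factor. One has $\Delta_{g^c}=\Delta_1+c^{-1}\Delta_2$. Set
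\[
\Gamma=\{y_1=y_2=0,\ x_1=x_2\},\qquad\Nb=\{|y_1|\leq1,\ |y_2|\leq1,\ |x_1-x_2|\leq1\}.
\]
For every $c$, the geodesics of $g^c$ are the pairs $(\gamma_1(t),\gamma_2(t))$, where $\gamma_i$ is a possibly constant geodesic of $g_i$. This proves the first item.

\subsubsection*{The case $c\in K$}
Take a subsequence along which $\lambda_{2,n}/\lambda_{1,n}\to c$. Let $v_{1,n}$ and $v_{2,n}$ be given by Proposition~\ref{prop:res}, normalized in $L^2$. Let $\beta\in\Con^\infty(\T)$ be nonzero and supported close to $0$. Set
\[
z_n=e^{i(\lambda_{1,n}x_1+\lambda_{2,n}x_2)}v_{1,n}(y_1)v_{2,n}(y_2),\qquad u_n=\beta(x_1-x_2)z_n,
\]
and $\Lambda_n^2=\lambda_{1,n}^2+\lambda_{2,n}^2/c$. The norm of $u_n$ is bounded below, and in $L^2$
\[
(\Delta_{g^c}+\Lambda_n^2)u_n=2i\Big(\frac{\lambda_{1,n}}{1+U_1}-\frac{\lambda_{2,n}}{c(1+U_2)}\Big)\beta'z_n+O(2^{-n}\Lambda_n)+O(1).
\]
The right-hand side is $o(\Lambda_n)$, since $U_1$ and $U_2$ tend to $0$ uniformly on $\supp z_n$. If $\supp\beta$ is small and $n$ is large, $u_n$ vanishes in $\omega$. After normalization we obtain an invisible sequence. By Proposition~\ref{prop:crit}, $g^c$ is not observable from $\omega$.

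\subsubsection*{The case $c\notin K$}
We may assume $\omega=\T^4\setminus\Nb$. We suppose that $(\lambda_k,u_k)$ is an invisible sequence for $(g^c,\omega)$, and we prove that $c\in K$.

Let $(\gamma_1,\gamma_2)$ be a nonconstant geodesic that stays in $\Nb$ for all times. By Lemma~\ref{lem:geod}, each $\gamma_i$ is constant or lies in $\{y_i=0\}$. So $\dot x_1$ and $\dot x_2$ are constant, and they are equal because $|x_1-x_2|\leq1$ for all times. It follows that $y_1=y_2=0$. Lemma~\ref{lem:momentum} thus applies to $X=\d_{x_1}-c^{-1}\d_{x_2}$.

On each factor, choose an orthonormal basis of joint eigenfunctions of $-i\d_{x_i}$ and $(-\Delta_i)^{1/2}$, with eigenvalues $m_i$ and $\nu_i$. One has
\begin{equation}\label{eq:mnu}
m_i^2\leq(1+\max U_i)\,\nu_i^2 .
\end{equation}
The squared moduli of the coefficients of $u_k$ in the product basis define a probability. We call a property \emph{typical} if its probability tends to $1$ as $k\to\infty$. The equation for $u_k$ and Lemma~\ref{lem:momentum} show that, typically,
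\begin{equation}\label{eq:typ}
|\nu_1^2+\nu_2^2/c-\lambda_k^2|\leq\lambda_k,\qquad m_1-m_2/c=o(\lambda_k).
\end{equation}
Set $\alpha_1=(\lambda_k^2-\nu_2^2/c)_+^{1/2}$ and $\alpha_2=\big(c(\lambda_k^2-\nu_1^2)\big)_+^{1/2}$. Typically $\alpha_i=\nu_i+o(\lambda_k)$.

Fix $\eps>0$ and $0<\delta<1/10$. Decompose $u_k$ according to $m_1$ and to the basis of the second factor. This decomposition is orthogonal in $L^2(\T^4)$ and in $L^2(|y_1|>1)$. On a component with $\alpha_1>0$, the operator $\Delta_{g^c}+\lambda_k^2$ acts as $\Delta_1+\alpha_1^2$. Apply Proposition~\ref{prop:nonres}, with $\lambda=\alpha_1$, to all the components for which $\alpha_1\geq\eps\lambda_k$ and \eqref{eq:hyp} holds. Summing the squares, we find that their total mass is at most
\[
C_\delta\Big((\eps\lambda_k)^{-2}\|(\Delta_{g^c}+\lambda_k^2)u_k\|^2_{L^2}+\|u_k\|^2_{L^2(\omega)}\Big)=o(1).
\]
The same argument applies to the second factor. Therefore, typically, for $i=1,2$,
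\begin{equation}\label{eq:imp}
\alpha_i\geq\eps\lambda_k\ \Longrightarrow\ \Big|1-\frac{m_i^2}{\alpha_i^2}\Big|<\delta\ \text{ and }\ \Big|\log\frac{\alpha_i}{\lambda_{i,n_i}}\Big|<\delta\ \text{ for some }n_i .
\end{equation}

For $k$ large, pick a basis element for which all these typical properties hold. By \eqref{eq:typ}, one of the two $\alpha_i$ is bounded below by a fixed multiple of $\lambda_k$. By \eqref{eq:imp}, the same is true of the corresponding $|m_i|$. By \eqref{eq:typ} and \eqref{eq:mnu}, it is then true of the other $|m_i|$ and of the other $\alpha_i$. These multiples depend only on $c$, $U_1$ and $U_2$. If $\eps$ was chosen small enough, \eqref{eq:imp} thus applies to both indices, and for $k$ large
\[
\frac{\lambda_{2,n_2}}{\lambda_{1,n_1}}=\frac{|m_2|}{|m_1|}\big(1+O(\delta)\big)=c\big(1+O(\delta)\big).
\]
The integers $n_1$ and $n_2$ tend to infinity with $k$, so \eqref{eq:lac} forces $n_1=n_2$ for $k$ large. Hence $c$ lies within distance $O(c\delta)$ of $K$. As $\delta$ is arbitrary and $K$ is closed, $c\in K$. Proposition~\ref{prop:crit} concludes the proof. \qed

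\subsection{Proof of Theorem~\ref{th:sharp}}
First let $\M_0=\T^2_{x,y}\times\T^{d-2}_z$, with the metrics $g^\sharp\oplus dz^2$ and $g^\flat\oplus dz^2$. The variable $z$ is omitted if $d=2$. Set $\Gamma=\{y=0,\ z=0\}$ and $\Nb=\{|y|\leq1,\ |z|\leq1\}$.

The closed GCC fails because of $\Gamma$. The weak GCC holds for $\M_0\setminus\Nb$ and some $T$. Indeed, a unit speed geodesic with $|\dot z|\geq1/2$ leaves $\Nb$ in bounded time, and if $|\dot z|<1/2$ we apply Lemma~\ref{lem:geod} to the first factor.

For $g^\sharp\oplus dz^2$, let $\beta(z)$ be a bump function supported close to $0$. By Proposition~\ref{prop:res}, the functions $\beta(z)e^{i\lambda_nx}v_n(y)$ form an invisible sequence after normalization.

For $g^\flat\oplus dz^2$, suppose that $(\lambda_k,u_k)$ is invisible for $\M_0\setminus\Nb$. Geodesics that stay in $\Nb$ satisfy $\dot z=0$. By Lemma~\ref{lem:momentum}, the Fourier modes $e^{im'\cdot z}$ of $u_k$ with $|m'|\geq\lambda_k/2$ have total mass $o(1)$. To the other modes, further decomposed in $x$, we apply Proposition~\ref{prop:nonres} with $\lambda=(\lambda_k^2-|m'|^2)^{1/2}$. Their total mass is $o(1)$ too, a contradiction. By Proposition~\ref{prop:crit}, the theorem holds on $\M_0$.

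Now let $\M$ be arbitrary. A neighborhood of $\Nb$ in $\M_0$ is diffeomorphic to $\T\times\R^{d-1}$, so it embeds in $\M$. We transport the two metrics and, after shrinking the neighborhood, extend them to $\M$. The statements on geodesics and the quasimodes for $g^\sharp$ only involve this neighborhood.

It remains to transfer observability for $g^\flat$. Let $(\lambda_k,u_k)$ be invisible for $\M\setminus\Nb$. Multiplying the equation by $\zeta^2\bar u_k$, with $\zeta$ supported in $\M\setminus\Nb$, shows that $\nabla u_k=o(\lambda_k)$ in $L^2_{\rm loc}(\M\setminus\Nb)$. Multiplying $u_k$ by a cutoff equal to $1$ near $\Nb$ therefore produces an invisible sequence on $\M_0$. We have seen that there is none. \qed

\section{Necessity of geometric control: proof of Theorems~\ref{th:threshold} and~\ref{th:stable}}\label{sec:nec}

\subsection{Proof of Theorem~\ref{th:threshold}}
If $I(\vr)<\infty$, statements (2) and (3) fail by Theorem~\ref{th:sharp}. Statement (4) fails by Theorem~\ref{th:main} with $K=\{1\}$, applied to $c=2$ and $c=1$. We now assume $I(\vr)=\infty$.

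\smallskip
\emph{Uniqueness of geodesics.} We use the second order version of Osgood's argument, familiar from kinetic theory; see for instance \cite{CISS}. Let $x$ and $\tilde x$ be geodesics with the same data at $t=0$. In a chart, set $D(t)=\int_0^t\int_0^s|\ddot x-\ddot{\tilde x}|$ for small $t\geq0$. The Christoffel symbols have modulus of continuity $C\vr$, so $D''\leq C(\vr(D)+D')$. Multiplying by $D'\geq0$ and using the Gr\"onwall lemma gives
\[
(D')^2\leq C\int_0^D\vr(r)\,dr\leq CD\vr(D).
\]
As $I(\vr)=\infty$, this forces $D=0$. So the weak GCC and the GCC coincide, and (3) follows from Theorem~\ref{th:BDLR}.

\smallskip
\emph{Necessity.} Given uniqueness, (2) is the boundaryless counterpart of the necessary condition of \cite{BDLR1}. We include a short proof. Let $\gamma$ be a unit speed geodesic that avoids $\overline\omega$ on $[0,T]$. Let $(x_0,\xi_0)$ be its initial point in the unit cotangent bundle. In a chart, choose real $\beta_k\in\Con_c^\infty$ with $\|\beta_k\|_{L^2}=1$, $\|\nabla\beta_k\|_{L^2}=o(k)$, and supports shrinking to $x_0$. Let $u_k$ solve $P_gu_k=0$ with initial data $(k^{-1},-i)\beta_ke^{ikx\cdot\xi_0}$. Then $\E(u_k)\to1$ and $u_k\rightharpoonup0$ in $H^1_{\rm loc}$.

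Let $\mu$ be a defect measure of $(u_k)$, and push it forward by $(t,x,\tau,\xi)\mapsto(t,x,-\xi/\tau)$. By conservation of energy, the image is a constant multiple of $dt\otimes\mu_t$, where the $\mu_t$ are probability measures on the unit cotangent bundle. By \eqref{eq:mdm} they solve the continuity equation of the geodesic vector field. The superposition principle \cite[Theorem 3.4]{AC} and uniqueness show that $\mu_t$ is the image of a probability measure $\mu_0$ under the geodesic flow. By finite speed of propagation, $\mu_0$ is carried by the fiber above $x_0$.

For small $t$, consider the momentum $-\operatorname{Re}\int\d_t\bar u_k\,\d_{x_j}u_k\,d\mathrm{vol}_g$. Its time derivative is bounded by $C\E(u_k)$, and its value at $t=0$ tends to $\xi_{0,j}$. Letting $k\to\infty$ and then $t\to0$ gives $\int\xi\,d\mu_0=\xi_0$. Since $|\xi|_g=|\xi_0|_g=1$, the measure $\mu_0$ is the Dirac mass at $(x_0,\xi_0)$. Thus $\mu$ is carried above the curve $(t,\gamma(t))$, and $\d_tu_k\to0$ in $L^2((0,T)\times\omega)$. This contradicts \eqref{eq:obs} and proves (2).

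Finally, under the assumptions of (4), statement (2) shows that all geodesics meet $\overline\omega$ within a bounded length. Every open neighborhood of $\overline\omega$ then fulfills the GCC for $\tilde g$ in some time, and Theorem~\ref{th:BDLR} applies. \qed

\subsection{Proof of Theorem~\ref{th:stable}}
Every branch becomes the only branch for some nearby smooth metric.

\begin{lemma}\label{lem:perturb}
Let $\gamma:[0,T]\to\M$ be a unit speed geodesic of a $\Con^1$-metric $g$. There are smooth metrics $g_k\to g$ in $\Con^1$, with unit speed geodesics $\gamma_k\to\gamma$ uniformly on $[0,T]$.
\end{lemma}

A proof is given below. If $\gamma$ avoids $\overline\omega$ on $[0,T]$, so does $\gamma_k$ for $k$ large. Gaussian beams along $\gamma_k$ \cite{Ralston} show that $g_k$ is not observable from $\omega$ in time $T$. This proves the first item.

For the second item, let $\mathcal F(\omega,T,n)$ be the set of $\Con^1$-metrics for which \eqref{eq:obs} holds with $C=n$. This set is closed. Indeed, a solution for $g$ with smooth data is bounded in $H^2$, so replacing $g$ by $\tilde g$ changes it by $O(\|\tilde g-g\|_{\Con^1})$ in the energy norm on $[0,T]$. Let $\omega$ range over the finite unions of elements of a countable basis of the topology, $T$ over the positive rationals, and $n$ over the integers. The boundaries of these countably many sets are closed and nowhere dense. By the Baire theorem, the complement $\mathcal R$ of their union is a dense $G_\delta$ set.

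Let $g\in\mathcal R$ be observable from some $\omega$ in some time $T$, and suppose that a geodesic $\gamma$ avoids $\overline\omega$ on $[0,T]$. We can find $\omega'\supset\omega$ and $T'>T$ in the countable family such that $\gamma$ avoids $\overline{\omega'}$ on $[0,T']$. Then $g$ belongs to some $\mathcal F(\omega',T',n)$, hence to its interior. This contradicts the first item. \qed

\begin{proof}[Proof of Lemma~\ref{lem:perturb}]
Extend $\gamma$ to $[-1,T+1]$ and let $\eps>0$. The curve $\gamma$ is of class $\Con^2$. Choose a smooth metric $\tilde g$ that is $\eps$-close to $g$ in $\Con^1$, and a smooth curve $\tilde\gamma$ that is $\eps$-close to $\gamma$ in $\Con^2$. By transversality we may assume that $\tilde\gamma$ is embedded if $d\geq3$. If $d=2$, we may assume that its only self-intersections are finitely many interior transversal double points. Its covariant acceleration for $\tilde g$ is $O(\eps)$.

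We first straighten $\tilde\gamma$ near its double points. Let $t_0$ be a parameter of such a point, and let $\gamma_0$ be the $\tilde g$-geodesic with the same position and velocity as $\tilde\gamma$ at $t_0$. Let $\zeta\in\Con_c^\infty((-1,1))$ equal $1$ near $0$. In a chart, add $\zeta((t-t_0)/r)(\gamma_0-\tilde\gamma)$ to $\tilde\gamma$. For $r$ small, this term is $O(\eps)$ in $\Con^2$ and $O(\eps r)$ in $\Con^1$, so no new double point appears.

After reparametrization by arclength, the curvature vector $w(t)$ of $\tilde\gamma$ is thus $O(\eps)$ and vanishes near the double points. Multiply $w$ by a cutoff that equals $1$ near $[0,T]$ and vanishes near the endpoints of the curve. For $v$ normal to the curve, set
\[
\psi(\exp_{\tilde\gamma(t)}v)=\zeta(|v|/r)\,\tilde g(w(t),v),
\]
and extend $\psi$ by $0$. If $r$ is small, $\psi$ is well defined and smooth, with $\|\psi\|_{\Con^1}=O(\eps)$. Along $\tilde\gamma$ one has $\psi=0$ and $\nabla_{\!\tilde g}\psi=w$. Hence $\tilde\gamma$ is a unit speed geodesic of $e^{2\psi}\tilde g$ on $[0,T]$. It remains to let $\eps\to0$.
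\end{proof}

\end{document}
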